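\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,esint}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\renewcommand{\d}{\mathrm d}
\newcommand{\ddb}{\sqrt{-1}\partial\bar\partial}
\newcommand{\scal}{\mathrm R}
\newcommand{\CC}{\mathcal C}
\newcommand{\PP}{\mathcal P}
\newcommand{\EE}{\mathcal E}
\newcommand{\QQ}{\mathcal Q}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\re}{Re}

\title{Sharp scalar and Ricci curvature bounds\\for K\"ahler--Ricci shrinkers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the size of the scalar and Ricci curvatures of a K\"ahler--Ricci shrinker at every point, up to factors depending only on the dimension. Both are comparable to $\varrho(x)^{-2}$, where $\varrho(x)$ is the radius of the largest ball about $x$ on which the K\"ahler form is exact. In particular, $|\Ric|\le C_n\scal$ on every K\"ahler--Ricci shrinker.
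\end{abstract}

{\small\tableofcontents}

\section{Introduction}

Let $(X^n,J,g,\omega,f)$ be a K\"ahler--Ricci shrinker, that is, a complete K\"ahler manifold of complex dimension $n$ with $\nabla^{1,0}f$ holomorphic and
\begin{equation}\label{eq:shrinker}
\Ric(\omega)+\ddb f=\omega .
\end{equation}
Its scalar curvature $\scal$ is nonnegative \cite{Chen}. Adapting the method of Jian--Song \cite{JS} for compact flows, Li--Zhang \cite[Theorem~1.1]{LZ} recently proved that
\begin{equation}\label{eq:LZ}
\scal\le C_n .
\end{equation}

\subsection{Sharp curvature bounds}

The estimate \eqref{eq:LZ} leaves open whether it extends to the Ricci tensor, and where and how fast the curvature decays. In real dimension four, Munteanu--Wang \cite{MW} showed that $|\Rm|\le C\scal$ on a shrinker with bounded scalar curvature, where $C$ depends on the shrinker. See Li--Ou--Qu--Wu \cite{LOQW} for results in real dimension five and complex dimension three. In the opposite direction, Chow--Lu--Yang \cite{CLY} proved that $\scal$ decays at most quadratically on a nonflat shrinker. Zhang \cite{Zh} obtained uniform lower bounds for $\scal$ near a minimum point of $f$.

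We answer both questions in every dimension. Define the \emph{exactness radius}
\[
\varrho(x)=\sup\{r>0:\ \omega\text{ is $\d$-exact on }B(x,r)\}\in(0,\infty].
\]
By \eqref{eq:shrinker}, this is the radius at which balls about $x$ begin to detect the real first Chern class. The function $\varrho$ is either $1$-Lipschitz or identically infinite.

\begin{theorem}\label{thm:main}
There is a constant $C_n<\infty$ such that, at every point of every K\"ahler--Ricci shrinker of complex dimension $n$, we have $\varrho\ge C_n^{-1}$ and
\begin{equation}\label{eq:main}
C_n^{-1}\varrho^{-2}\le\scal\le\sqrt n\,|\Ric|\le C_n\,\varrho^{-2}.
\end{equation}
\end{theorem}

Since the upper and lower bounds agree, \eqref{eq:main} is optimal at every point, apart from the value of $C_n$. Our proof uses \eqref{eq:LZ} and gives no effective value of $C_n$. We make no assertion about the full curvature tensor.

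\begin{corollary}\label{cor:main}
Every K\"ahler--Ricci shrinker has the following properties, with positive constants depending only on $n$.
\begin{enumerate}
\item[(a)] $|\Ric|\le C_n\scal\le C_n'$.
\item[(b)] $\scal(y)\ge c_n\scal(x)\big/\big(1+\scal(x)d(x,y)^2\big)$ for all $x,y\in X$.
\item[(c)] $\scal\ge c_n(1+d(\cdot,\Sigma))^{-2}$, where $\Sigma$ is the union of all compact holomorphic curves. In particular, $c_n\le\scal\le C_n$ everywhere if the Fano fibration of Sun--Zhang \cite{SZ} is not birational.
\end{enumerate}
\end{corollary}

The decay of the scalar curvature is obtained by evolving a local primitive of the Ricci form by the Hodge heat flow. This use of one-forms is inspired by \cite{JS,LZ}. The passage from the scalar curvature to the Ricci tensor rests on an elliptic estimate, which takes up most of the paper.

\subsection{A Schauder estimate for the complex Hessian}

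We call a pointed K\"ahler manifold $(M^n,\omega,p)$ \emph{$\kappa$-admissible} if the following conditions hold.
\begin{enumerate}
\item[(i)] $B(p,1)\Subset M$, $|\Ric|\le1$ on $B(p,1)$, and $\Vol B(p,1)\ge\kappa$.
\item[(ii)] $M$ carries some complete K\"ahler metric, and $\lambda\omega$ is the curvature form of a Hermitian holomorphic line bundle for some $0<\lambda\le1$.
\item[(iii)] $\Ric(\omega)+\ddb\theta\ge-\omega$ on $M$, for a smooth function $\theta$ with $|\theta|\le1$ on $B(p,1)$.
\end{enumerate}

\begin{theorem}\label{thm:schauder}
Let $(M^n,\omega,p)$ be $\kappa$-admissible, $n\ge2$, and $0<\alpha<1$. Every smooth real function $u$ on $B(p,1)$ satisfies
\begin{equation}\label{eq:schauder}
|\ddb u|(p)\le C(n,\kappa,\alpha)\big(\|u\|_{L^\infty}+\|\Delta u\|_{C^\alpha}\big).
\end{equation}
Moreover, for every $\eta>0$,
\begin{equation}\label{eq:schauder2}
|\ddb u|(p)\le\eta\|u\|_{L^\infty}+C(n,\kappa,\alpha,\eta)\big(\|\ddb u\|_{L^2}+\|\Delta u\|_{C^\alpha}\big).
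\end{equation}
\end{theorem}

Donaldson \cite{Do} proved an estimate of this type for a model cone metric. On a Ricci-flat K\"ahler cone, harmonic functions of subquadratic growth are pluriharmonic \cite{CH,HS}. The difficulty lies in those of exactly quadratic growth, because an error is made at each of arbitrarily many scales. We sum these errors in two steps. First, we prove a \L ojasiewicz type inequality for Colding's monotone quantity \cite{Co}. For cones with smooth cross-section, such an inequality is due to Colding--Minicozzi \cite{CM}. Our cones are singular, and we use pluripotential theory instead. Second, we show that only the $(1,1)$-part of the deviation from a cone enters the error, and that this part is summable.

\subsection*{Organization}
Section~\ref{sec:cones} constructs K\"ahler potentials at almost conical scales. Section~\ref{sec:loj} proves the \L ojasiewicz inequality, and Section~\ref{sec:schauder} proves Theorem~\ref{thm:schauder}. Section~\ref{sec:flow} proves Theorem~\ref{thm:main} and Corollary~\ref{cor:main}. From the earlier sections it uses only Theorem~\ref{thm:schauder} and Lemma~\ref{lem:stein}.

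\subsection*{Notations and conventions}
We write $\Delta=\operatorname{tr}_\omega\ddb=\frac12\Delta_g$, $\scal=\operatorname{tr}_\omega\Ric(\omega)$, and $\square=\partial_t-\Delta$. The norm $|\Ric|$ is that of the real Ricci tensor. Functions are integrated against $\omega^n$. The shrinkers with $n=1$ are $\mathbb C$ and $\mathbb P^1$, so we assume $n\ge2$. We use freely the gradient, Green function, Sobolev, and mean value estimates that hold on noncollapsed balls with bounded Ricci curvature. We also use the interior $W^{2,2}$ estimate given by Bochner's formula.

\section{Cones and K\"ahler potentials}\label{sec:cones}

In Sections~\ref{sec:cones}--\ref{sec:schauder}, all manifolds are $\kappa$-admissible and constants may depend on $n$ and $\kappa$. Enlarging the metric by any constant factor gives a $c_n\kappa$-admissible manifold.

\subsection{Limit cones}

A \emph{limit cone} is a metric cone $(\CC,o)$ that is a pointed Gromov--Hausdorff limit of admissible manifolds rescaled by factors tending to infinity. Let $r=d(o,\cdot)$. A function on an open subset of $\CC$ is called holomorphic if it is locally bounded and holomorphic on the regular part. We use the following facts.
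\begin{enumerate}
\item[(C1)] The singular set is closed, has codimension at least four, and has zero capacity. The regular part is Ricci-flat K\"ahler with $\omega=\ddb(r^2/2)$, and the convergence is $C^{1,\alpha}$ there \cite{CC,CCT,DS1}.
\item[(C2)] A holomorphic function on a ball about $o$ is a locally uniformly convergent, $L^2$-orthogonal sum of homogeneous holomorphic functions. These span a finitely generated algebra. Homogeneous generators map $\CC$ homeomorphically onto an $n$-dimensional affine variety. The degrees of homogeneity are algebraic numbers.
\end{enumerate}
Fact (C2) is due to Donaldson--Sun \cite{DS2}. We use the version of Liu--Sz\'ekelyhidi \cite[Theorem~1, Corollary~2 and the discussion following it]{LS}. Their argument takes place on the cone and involves only its approximation by balls.

\begin{lemma}\label{lem:stein}
There are $r_0>0$ and $C<\infty$ with the following property. Every admissible manifold contains a Stein open set $W$ with $B(p,r_0)\subset W\subset B(p,1)$, on which $\omega=\ddb\varphi$ with $|\varphi|\le C$. Moreover, for some $m\le C$ there is a holomorphic section $\Omega$ of $K_W^m$ with $\big|\log|\Omega|\big|\le C$.
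\end{lemma}

\begin{proof}
This is the peak section construction of \cite[Section~3]{DS1}. We recall it because our curvature hypothesis is local.

Suppose that the first assertion fails along a sequence. Pass to a tangent cone of a limit. This gives integer multiples $k_i$ of $\lambda_i$, tending to infinity as slowly as we wish, such that $(M_i,k_i\omega_i,p_i)\to\CC$. The form $k_i\omega_i$ is the curvature of a line bundle $L_i$. On the regular part of $\CC$, a subsequence of the $L_i$ converges to a flat unitary bundle with its metric multiplied by $e^{-r^2/2}$.

Given $\epsilon>0$, choose by (C1) a function $\chi$, compactly supported in the regular part, with $\int(|\d\chi|^2+|1-\chi|^2)e^{-r^2/2}<\epsilon$. The flat holonomy on a compact neighborhood of its support lies in a compact abelian Lie group and is unchanged by dilations. Hence some $m$th power of it is as close to the identity as we wish. For the metrics $mk_i\omega_i$, the function $\chi$ then defines sections of $L_i^m$ whose $\bar\partial$ has squared norm at most $C\epsilon$. By (ii) and (iii), H\"ormander's theorem \cite[Chapter~VIII]{De} with weight $e^{-\theta}$ corrects them to holomorphic sections $s_i$.

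If $\epsilon$ is small, the gradient estimate makes $|s_i|^2$ uniformly close to $e^{-r^2/2}$ on the ball of radius $4$. There $-\log|s_i|^2$ is a bounded potential, and its sublevel set at height $1$ is Stein. This is a contradiction.

Now replace $M$ by $W$, on which the Ricci curvature is bounded. Repeat the construction for $L_i$ and $L_i\otimes K$ with a common $m$. The quotient of the two sections is $\Omega$, on a smaller set $W$.
\end{proof}

\begin{lemma}\label{lem:approx}
Suppose that $M_i\to\CC$. A holomorphic function on a ball about $o$ is, on each smaller ball, a uniform limit of holomorphic functions on the $M_i$. The same holds, with pluriharmonic approximants, for a real Lipschitz function that is pluriharmonic on the regular part.
\end{lemma}

\begin{proof}
By (C2) we may assume that the holomorphic function is homogeneous. Cut it off near the singular set and transplant it to $M_i$. Its $\bar\partial$ then tends to zero in $L^2$ on bounded sets. Correct it on the Stein set given by Lemma~\ref{lem:stein} at a large fixed scale, and apply the gradient estimate.

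Let $u$ be pluriharmonic and $\xi=\nabla^{1,0}(r^2/2)$. Then $\xi u$ is holomorphic and $O(r)$, and $u(x)=u(o)+2\re\int_0^1(\xi u)(sx)\,\d s/s$. So $u$ is the real part of a holomorphic function.
\end{proof}

\subsection{The Green function}

After a fixed rescaling, we may assume that $|\Ric|\le1$ on $B(p,10)$, and that $\varphi$ and $\log|\Omega|$ are uniformly Lipschitz there. Put $B_j=B(p,2^{-j})$ and
\[
\|u\|_j=\Big(\fint_{B_j}|u|^2\Big)^{1/2},\qquad
[u]_j=4^j\inf\{\|u-h\|_j:\ h\text{ pluriharmonic on }B_j\}.
\]
Clearly $[u]_{j+1}\le C[u]_j$. Applying Lemma~\ref{lem:stein} at each scale gives $[\varphi]_j\le C$. Working \emph{at scale $j$} means using the metric $4^j\omega$. Its balls about $p$ are denoted by $B(s)$.

Let $G(x,y)$ be the Dirichlet Green function of $B(p,4)$. Following Colding \cite{Co}, define $b$, $q$ and $E$ by
\[
b^{1-n}=c_nG(\cdot,p),\qquad q=|\partial b|^2/b,\qquad E=\nabla^2b-qg.
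\]
On $B(p,2)$, the function $b$ is comparable to $d(p,\cdot)^2$ and $q\le C$. We choose $c_n$ so that Green's formula reads
\begin{equation}\label{eq:flux}
\int u\,\chi(b)\,q=n\,u(p)\int_0^\infty\chi(t)t^{n-1}\d t
\end{equation}
for harmonic $u$ and cutoff functions $\chi$. We have $\Delta b=nq$, so $E$ is trace-free. Direct computation gives
\begin{equation}\label{eq:E}
\begin{gathered}
E(\nabla b)=b\nabla q,\qquad \operatorname{div}E=(2n-1)\nabla q+\Ric(\nabla b),\\
2\Delta(qb^{1-n})=b^{-n}\big(|E|^2+\Ric(\nabla b,\nabla b)\big).
\end{gathered}
\end{equation}

The last Ricci term has Green potential $O(d(p,\cdot)^{3-2n})$. Up to this error, $(C-q)b^{1-n}$ is positive and superharmonic. Its Riesz decomposition gives
\[
q(x)=a-\int_{B_0}\frac{G(x,y)}{G(x,p)}\,\d\mathfrak m(y)+O(d(p,x))\quad\text{on }B_1,
\]
where $\mathfrak m=c_n'b^{-n}|E|^2\omega^n$, $a$ is a constant, and $|a|+\mathfrak m(B_0)\le C$. Set
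\[
a_j=a-\mathfrak m(B_j),\qquad \Theta_j=a_j^{n-1},\qquad
\delta_j=2^{-j}+\sum_{k\ge0}2^{-|j-k|}(a_{k+1}-a_k).
\]
Then $a_j$ is nondecreasing, $\sum_j\delta_j\le C$, and $\delta_{j\pm1}\le2\delta_j$. For $y\in B_k\setminus B_{k+1}$, the mean of $|G(x,y)/G(x,p)-\mathbf 1_{B_j}(y)|$ over $x\in B_j\setminus B_{j+1}$ is at most $C2^{-|j-k|}$. Summing over annuli, we obtain
\begin{equation}\label{eq:q}
\fint_{B_j}\big(|q-a_j|+|E|^2\big)\le C\delta_j .
\end{equation}

We call $j$ \emph{good} if $\delta_j$ is smaller than a sufficiently small constant. At good scales, \eqref{eq:flux} and \eqref{eq:q} give $C^{-1}\le a_j\le C$. Put $\beta_j=4^jb/a_j$ and $\tilde q=q/a_j$. At scale $j$ we have $\Delta\beta_j=n\tilde q$ and $|\partial\beta_j|^2=\tilde q\beta_j$.

\begin{lemma}\label{lem:cone}
Consider a sequence of manifolds and scales with $\delta_j\to0$. A subsequence converges to a limit cone $\CC$. Moreover, $\beta_j\to r^2/2$ and $\Theta_j\to V(\CC):=\int_{\{r^2<2\}}\omega^n$.
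\end{lemma}

\begin{proof}
By \eqref{eq:q}, a limit $\beta$ of the $\beta_j$ satisfies $\Delta\beta=n$, and $\sqrt{2\beta}$ is $1$-Lipschitz. Thus $\beta-r^2/2$ is nonpositive and vanishes at the base point. It is subharmonic by Laplacian comparison, so it vanishes identically. Now \eqref{eq:flux} shows that $\{r^2/2<t\}$ has $\omega^n$-volume $t^n\lim\Theta_j$. The limit is therefore a metric cone \cite{CC}.
\end{proof}

\subsection{Potentials at good scales}

\begin{lemma}\label{lem:poincare}
For every $\eta>0$ there is $C_\eta$ such that, if $\delta_j\le C_\eta^{-1}$, then every real function $u$ satisfies
\[
[u]_{j+2}\le\eta[u]_j+C_\eta\big(\|\ddb u\|_{j+1}+\|\Delta u\|_j\big).
\]
\end{lemma}

\begin{proof}
Solving a Dirichlet problem on $B_j$ reduces the claim to harmonic $u$. Normalize a sequence of counterexamples by $[u]_j=1$. After subtracting pluriharmonic functions, it subconverges to a locally Lipschitz function on the unit ball of a limit cone. The limit is pluriharmonic on the regular part of $B(1/2)$. Lemma~\ref{lem:approx} then gives $[u]_{j+2}\to0$, a contradiction.
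\end{proof}

For good $j$, set
\[
\psi_j=b/a_j-\varphi,\qquad \gamma=\tfrac1{2n},\qquad \zeta_j=[\psi_j]_{j-3}+\delta_j^{1/2+\gamma}.
\]
At scale $j$, let $v$ solve $\Delta v=n(\tilde q-1)$ with zero boundary values on a ball of fixed radius. Since $\tilde q$ is bounded, \eqref{eq:q} and the Sobolev inequality give
\begin{equation}\label{eq:v}
\|v\|_{W^{1,2}}\le C\|\tilde q-1\|_{L^{2n/(n+1)}}\le C\delta_j^{1/2+\gamma}.
\end{equation}
The function $4^j\psi_j-v$ is harmonic.

\begin{lemma}\label{lem:potential}
At a good scale $j$ we have $\zeta_j\le C\delta_j^{1/2}$. There is a K\"ahler potential $\phi_j$ on $B(8)$, uniformly Lipschitz on $B(4)$, such that $Z=|\partial\phi_j|^2-\phi_j$ satisfies the following on $B(4)$:
\[
Z\le0,\qquad \|\phi_j-\beta_j\|_{W^{1,2}}\le C\zeta_j,\qquad
\|Z\|_{L^2}+\|\nabla^{2,0}\phi_j\|_{L^2}\le C\delta_j^{1/2}.
\]
Moreover, $\|\phi_{j+1}-4\phi_j\|_{C^1(B(2))}\le C(\zeta_j+\zeta_{j+1})$.
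\end{lemma}

\begin{proof}
We have $[\psi_j]_j\le C$, and $\|\ddb\psi_j\|_j\le C\delta_j^{1/2}$ by \eqref{eq:q}. Lemma~\ref{lem:poincare} gives $[\psi_{j+2}]_{j+2}\le\frac14[\psi_j]_j+C\delta_j^{1/2}$. At the beginning of a run of good scales, $\delta_j$ is bounded below. Since $\delta_j\le4\delta_{j+2}$, induction gives $[\psi_j]_j\le C\delta_j^{1/2}$. The bound for $\zeta_j$ follows.

Choose a potential $\phi$ with $\|\phi-\beta_j\|_{L^2(B(8))}\le C\zeta_j$. By \eqref{eq:v} and interior estimates, the difference is $O(\zeta_j)$ in $W^{1,2}(B(6))$ and $O(\delta_j^{1/2})$ in $W^{2,2}(B(6))$. Hence $Z$ is $O(\zeta_j)$ in $L^1$, while $Z$ and $\nabla^{2,0}\phi$ are $O(\delta_j^{1/2})$ in $L^2$. Bochner's formula gives $\Delta Z\ge|\nabla^{2,0}\phi|^2-C4^{-j}$, so $Z\le C\zeta_j$ on $B(4)$. Take $\phi_j=\phi+C\zeta_j$. The last assertion holds because $\phi_{j+1}-4\phi_j$ is harmonic and satisfies the corresponding $L^2$ bound on $B(4)$.
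\end{proof}

When the scale is understood, we omit $j$ and write
\[
\xi=\nabla^{1,0}\phi,\qquad D_t=\{\phi<t\}\cap B(4),\qquad D=D_1.
\]
The function $\phi$ is uniformly close to $d(p,\cdot)^2/2$. So for $\frac18\le t\le1$, the set $D_t$ is Stein and close to $B(\sqrt{2t})$.

\begin{lemma}\label{lem:mean}
If $\frac12\le t\le1$ and $u\in L^2(D_t)$ is harmonic, then
\[
\Big|t^{-n}\int_{D_t}u-\Theta\,u(p)\Big|\le C\delta^{1/2}\|u\|_{L^2(D_t)}.
\]
\end{lemma}

\begin{proof}
We have $\Delta\phi^{1-n}=n(n-1)Z\phi^{-n-1}$. For $\frac18\le s\le\frac14$, Green's formula gives
\[
t^{-n}\int_{D_t}u-s^{-n}\int_{D_s}u=-\int_{D_t\setminus D_s}uZ\phi^{-n-1}.
\]
A smooth average in $s$ of the second term equals $\int u\chi(\phi)$, where $n\int_0^\infty\chi(s)s^{n-1}\d s=1$. By \eqref{eq:flux}, $\int u\chi(\beta)\tilde q=\Theta u(p)$. The two weights differ by $O(\delta^{1/2})$ in $L^1$, and $|u|\le C\|u\|_{L^2(D_t)}$ on their supports.
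\end{proof}

\section{A \L ojasiewicz inequality}\label{sec:loj}

A \emph{$(V,\epsilon)$-neck} is an interval of integers $[j_-,j_+]$ on which $\delta_j\le\epsilon$ and $|\Theta_j-V|\le\epsilon$. On a neck, put $\ell_j=1+\min\{j-j_-,j_+-j\}$.

\begin{proposition}\label{prop:loj}
For every $V>0$ there are $\epsilon>0$ and $C<\infty$ such that, on every $(V,\epsilon)$-neck,
\[
\sum_{\ell_j\ge T}\delta_j\le C/T\qquad\text{for all }T\ge1.
\]
\end{proposition}

The proof is by contradiction. In the lemmas below, constants may depend on the sequence under consideration but not on its terms, and we pass to subsequences freely.

\subsection{Monge--Amp\`ere masses}

Fix a sequence converging to $\CC$ as in Lemma~\ref{lem:cone}, and let $V=V(\CC)$. A \emph{frame} is a homogeneous basis $f_1,\dots,f_N$ for the holomorphic functions on $\CC$ of positive degree below some cutoff, which generates the algebra in (C2). Let $d=(d_1,\dots,d_N)$ be its degrees.

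Any $n+1$ of the $f_a$ satisfy a polynomial relation. Multiply $f_a$ by $e^{sc_a}$, with $(c_a)$ generic and $s$ large. In each of these finitely many relations, one coefficient then exceeds the sum of the others in absolute value. Hence $|f_a|=1$ holds for at most $n$ indices at any point. By homogeneity, at each point other than $o$, at most $n$ of the numbers $d_a^{-1}\log|f_a|$ are maximal. After a dilation, we also have $\{\max|f_a|\le1\}\subset B(1/2)$. We always normalize frames in this way.

Let $F=(f_a)$ also denote holomorphic functions on the balls $B(8)$ of the sequence, converging to a frame. For $\lambda\in\mathbb R^N$ near $d$ and a set $I$ of $n$ indices, put
\[
t_a=\lambda_a^{-1}\log|f_a|^2,\quad \Psi=\max_at_a,\quad
\lambda_I=\sum_{a\in I}\lambda_a,\quad \d f_I=\bigwedge_{a\in I}\d f_a,\quad g_I=(\d f_I)^m/\Omega.
\]
Here $\Omega$ is multiplied by a constant so that $|\Omega|(p)=1$ at scale $j$. Then $|\nabla\Omega|\le C2^{-j}$, so $\Omega$ has a parallel limit. Hence $g_I$ converges to a homogeneous function of degree $m(d_I-n)$.

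\begin{lemma}\label{lem:mass}
There is a smooth function $v(\lambda)$ near $d$ such that, for all late terms of the sequence,
\[
\int_{D_t}\big(\ddb\max\{\Psi,-T\}\big)^n=v(\lambda),\qquad T\ge0,\quad\tfrac12\le t\le1 .
\]
If $y=\delta^{1/2}+\max_a\|\xi f_a-\lambda_af_a\|_{L^2(B(2))}$, then $|\Theta-v(\lambda)|\le Cy$. In particular, $v(d)=V$.
\end{lemma}

\begin{proof}
By Stokes' theorem we may take $T=0$. A maximum of at most $n$ pluriharmonic functions has zero Monge--Amp\`ere measure. The mass is therefore carried by the disjoint compact sets
\[
\{|f_a|=1\text{ for }a\in I,\ |f_a|<1\text{ for }a\notin I\}.
\]
The map $(f_a)_{a\in I}$ sends a neighborhood of such a set properly to a neighborhood of the unit torus, with some degree $k_I\ge0$. Thus the mass equals
\[
v(\lambda)=(2\pi)^n\sum_Ik_I\prod_{a\in I}\lambda_a^{-1}.
\]
The gradient estimate bounds the integers $k_I$, so they are constant along a subsequence.

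Let $u_0=\log\phi$, and let $u_1$ be a regularized maximum of the $t_a$, of small fixed width. Consider both on $\{\phi\ge\frac14\}$ and extend them smoothly inside. Let $\chi$ decrease from $1$ to $0$ on $[\frac12,1]$, and set $M_k=\int\chi(\phi)(\ddb u_k)^n$. Stokes' theorem and Lemma~\ref{lem:mean} give
\[
M_0=-\int\chi'(t)\,t^{-n}\Big(\int_{D_t}\omega^n\Big)\d t=\Theta+O(\delta^{1/2}).
\]
On $\{\frac12\le\phi\le1\}$, the objects $u_1-\Psi$, $\ddb u_1$ and $\ddb\Psi$ are locally pulled back from $\mathbb C^{n-1}$, by differences of at most $n$ of the functions $\lambda_a^{-1}\log f_a$. The $(n,n-1)$-current that compares the masses of $u_1$ and $\Psi$ therefore vanishes there. Hence $M_1=v(\lambda)$.

Finally, $|M_1-M_0|=|\int\Upsilon|$, where
\[
\Upsilon=\chi'(\phi)\,\partial(u_1-u_0)\wedge\bar\partial\phi\wedge\sum_{k=0}^{n-1}(\ddb u_1)^k\wedge(\ddb u_0)^{n-1-k}.
\]
All factors are bounded, and $\iota_\xi\bar\partial\phi=0$. A regularized maximum commutes with the addition of constants. It follows that $\xi u_k-1$ and $\iota_\xi\partial\bar\partial u_k$ are pointwise $O(|Z|+\sum|\xi f_a-\lambda_af_a|)$ for $k=0,1$. Since $\phi\Upsilon=\partial\phi\wedge\iota_\xi\Upsilon-Z\Upsilon$, we obtain $|M_1-M_0|\le Cy$. For $\lambda=d$ we have $y\to0$, which gives $v(d)=V$.
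\end{proof}

The next argument uses Berndtsson's convexity theorem in the manner of B\l ocki and Berndtsson--Lempert \cite{Bl,BL}.

\begin{lemma}\label{lem:upper}
Suppose that $T\ge2$, that $\Psi(p)\le-T-1$, and that $|\d f_I|^2\le Ke^{(n-\lambda_I)T}$ on $\{\Psi<-T\}\cap D$ for all $I$. Then
\[
\Theta\le v(\lambda)+C_K\big(T^{-1}+\delta^{1/2}\big).
\]
\end{lemma}

\begin{proof}
Let $H$ be $T$ times the regularized relative extremal function of $\{\Psi\le-T\}$ in $D$; see \cite{BT}. It is plurisubharmonic, takes values in $[-T,0]$, tends to zero at $\partial D$, and equals $-T$ on $\{\Psi<-T\}$. Its Monge--Amp\`ere measure is carried by $\{\Psi\le-T\}$. For $0<s<1$, this set lies in $\{\max\{\Psi,-T\}<sH\}\Subset D$. The comparison principle therefore gives $\int_D(\ddb H)^n\le v(\lambda)$.

Let $A=\int_D\omega^n$ and $A_t=\int_{\{H<-t\}}\omega^n$. Apply Cegrell's H\"older inequality \cite[Corollary~5.6]{Ce} to $H$ and $\phi-1$. Its proof is by integration by parts and is valid on $D$. We get
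\[
\int_D\ddb H\wedge\omega^{n-1}\le v(\lambda)^{1/n}A^{1-1/n}.
\]
For $u=\max\{H,-t\}$ it follows that
\[
\int|\partial u|^2=\int(-u)\Delta u\le nt\,v(\lambda)^{1/n}A^{1-1/n},\qquad
\int\langle\partial u,\partial\phi\rangle=n\int(-u)\ge ntA_t.
\]
Since $|\partial\phi|\le1$ on $D$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:capacity}
nt\,(A_t/A)^2\le(v(\lambda)/A)^{1/n}(1-A_t/A).
\end{equation}

Let $k(t)$ be the Bergman kernel of $\{H<-t\}$ on the diagonal at $p$, for the measure $\exp(-4^{-j}\phi)\,\omega^n$. This measure has nonnegative Ricci form. Apply Berndtsson's theorem \cite{Be} to the Stein manifold $\{(x,\tau):H(x)+\re\tau<0\}$; see \cite[Section~3.5]{GZ} for the proof on manifolds. It shows that $\log k(t)$ is convex for $t<T$.

Testing with constants gives $k(t)\ge(1-C\delta)/A_t$. By Lemma~\ref{lem:mean}, $A=\Theta+O(\delta^{1/2})$, and evaluation at $p$ has norm $O(\delta^{1/2})$ on holomorphic functions of mean zero. Hence $k(0)\le(1+C\delta)/A$.

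The map $F_T=(e^{\lambda_aT/2}f_a)$ is proper from $\{\Psi<-T\}\cap D$ to the unit polydisc. It is finite, because $D$ is Stein, and it sends $p$ into a fixed compact set. For holomorphic $h$, Lelong's mean value inequality \cite[Chapter~III]{De} gives
\[
|h(p)|^2\le C\int_{\{\Psi<-T\}}|h|^2F_T^*\omega_{\rm Euc}^n\le CKe^{nT}\int_{\{\Psi<-T\}}|h|^2\omega^n .
\]
So $k(T-1)\le CKe^{nT}$. By convexity,
\[
1-A_t/A\le\log(A/A_t)\le(n+C_K/T)t+C\delta,\qquad0<t\le1.
\]
Insert this into \eqref{eq:capacity} with $t=\delta^{1/2}$.
\end{proof}

The following lemma is an approximate form of the volume minimization principle of Martelli--Sparks--Yau \cite{MSY}.

\begin{lemma}\label{lem:lower}
If $\lambda\to d$ along the sequence and $y$ is as in Lemma~\ref{lem:mass}, then $\Theta\ge V-Cy$.
\end{lemma}

\begin{proof}
Let $\mathcal G$ consist of the $g_I$ and of finitely many monomials $F^\nu$, whose span on $\CC$ contains all the $g_I$. Give $g_I$ the weight $m(\lambda_I-n)$ and $F^\nu$ the weight $\nu\cdot\lambda$. Let $\mathfrak a$ be the affine space of those $\lambda$ for which any two members of $\mathcal G$ that are not orthogonal on the unit ball of $\CC$ have equal weights. It contains $d$.

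Fix $\lambda'\in\mathfrak a$ near $d$. On $\CC$, each $g_I$ is a combination of monomials of its own $\lambda'$-weight. So for each fixed $T$, late terms of the sequence satisfy the hypotheses of Lemma~\ref{lem:upper} for $\lambda'$, with $K$ independent of $T$. Pass to the limit and then let $T\to\infty$. This gives $v(\lambda')\ge V$.

Put $e_a=\xi f_a-\lambda_af_a$. Then $|\bar\partial e_a|\le C|\nabla^{2,0}\phi|$, so integration by parts gives $\|\partial e_a\|_{L^2(D)}\le Cy$. Also $\nabla_\xi\d f_a=(\lambda_a-1)\d f_a+\partial e_a$. Hence each member of $\mathcal G$ is an eigenfunction of $\xi$, with its weight as eigenvalue, up to an error $O(y)$ in $L^2(D)$. For holomorphic functions $h,h'$,
\begin{equation}\label{eq:symmetric}
\int_D(\xi h)\overline{h'}=\int_D\langle\partial h,\partial h'\rangle(1-\phi),
\end{equation}
and the right side is Hermitian. Thus $\lambda$ satisfies the equations of $\mathfrak a$ up to $O(y)$, and so lies within $Cy$ of $\mathfrak a$. Lemma~\ref{lem:mass} completes the proof.
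\end{proof}

\subsection{Holomorphic functions on necks}

Now fix a sequence of $(V,\epsilon)$-necks with $\epsilon\to0$. We argue as in \cite[Section~3]{DS2}. Let $2^{-d_k(j)}$ be the singular values of the restriction of holomorphic functions from $B_j$ to $B_{j+1}$, for the norms $\|\cdot\|_j$ and $\|\cdot\|_{j+1}$. Along scales converging to a cone, $d_k(j)$ tends to the $k$th degree of that cone, by Lemma~\ref{lem:approx} and the min-max principle. So $d_k(j+1)-d_k(j)\to0$ uniformly on the necks, and all limit values are algebraic. The oscillation of $d_k$ over the neck therefore tends to zero. After passing to a subsequence, all cones arising from the necks have the same degrees, with the same multiplicities.

\begin{lemma}\label{lem:growth}
Suppose that $0<\alpha<\alpha'$ and that $[\alpha,\alpha']$ contains no degree. The following holds for late terms of the sequence. Let $j\le k\le l$ lie in the neck. Let $\PP$ be a space of holomorphic functions on $B_j$, whose dimension is the number of degrees below $\alpha$, and on which $\|f\|_{j+1}\ge2^{-\alpha}\|f\|_j$.
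\begin{enumerate}
\item[(a)] We have $\|f\|_{k+1}\ge2^{-\alpha}\|f\|_k$ for all $f\in\PP$.
\item[(b)] For each holomorphic $h$ on $B_k$, there is $f\in\PP$ with $\|h-f\|_s\le C2^{-\alpha'(s-k)}\|h\|_k$ for $k\le s\le l$.
\end{enumerate}
\end{lemma}

\begin{proof}
On a cone, $\log\|f\|_s$ is strictly convex in $s$ unless $f$ is homogeneous. By compactness, the inequality $\|f\|_{s+1}\ge2^{-\alpha}\|f\|_s$ therefore passes from $s$ to $s+1$. The same is true for $\alpha'$. This proves (a).

For (b), assume that $h\notin\PP$. By compactness and a dimension count, $\PP+\mathbb Ch$ contains a function $h'$ with $\|h'\|_{l+1}<2^{-\alpha'}\|h'\|_l$. By (a), we may take $h'=h-f$ with $f\in\PP$. The same decay then holds at every step from $k$ to $l$. Finally,
\[
2^{-\alpha}\|f\|_k\le\|f\|_{k+1}\le C\|h\|_k+2^{-\alpha'}\|f\|_k,
\]
so $\|h'\|_k\le C\|h\|_k$.
\end{proof}

Such spaces $\PP$ are obtained by approximating the functions of degree below $\alpha$ on a limit cone. By (a), along any sequence of later scales they again converge to the span of the functions of degree below $\alpha$.

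\begin{lemma}\label{lem:loj}
For every $V$ there are $\epsilon$ and $C$ such that, on every $(V,\epsilon)$-neck,
\[
|\Theta_j-V|\le Ce_j,\qquad e_j:=\ell_j^{-1}+\sum_k(1+|j-k|)^{-2}\delta_k^{1/2}.
\]
\end{lemma}

\begin{proof}
Otherwise there are necks as above and indices $j$ with $|\Theta_j-V|/e_j\to\infty$. Then $\ell_j\to\infty$. Let $\CC$ be the limit at scale $j$, so that $V(\CC)=V$. Choose a gap $[\alpha,\alpha']$ so high that the functions of degree below $\alpha$ generate the algebra of $\CC$. The set of cones arising from the necks is compact. So we may also assume that, on each of them, the functions of positive degree below $\alpha$ vanish simultaneously only at the vertex.

\emph{Lower bound.} Choose $\PP$ at the first scale of the neck, containing the constants. For $k\ge j_-+3$, set
\[
y_k=\sup_{f\in\PP}\inf_{f'\in\PP}\|\xi_kf-f'\|_{k-1}/\|f\|_k\le C.
\]
By H\"ormander's estimate on $D$, the function $\xi_kf-f'$ is holomorphic on $B_k$ up to an error $C\delta_k^{1/2}\|f\|_k$. Apply Lemma~\ref{lem:growth}(b) to its holomorphic part and (a) to $f$. Compare $\xi_{k+l}$ with $\xi_k$ by Lemma~\ref{lem:potential}. This gives
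\[
y_{k+l}\le C2^{-(\alpha'-\alpha)l}y_k+C_l\delta_k^{1/2}.
\]
Fix $l$ so that the first coefficient is at most $\frac12$. Iteration gives $y_j\le Ce_j$.

At scale $j$, diagonalize the Hermitian form \eqref{eq:symmetric} on $\PP$ with respect to the inner product of $L^2(D)$. The nonconstant eigenfunctions converge, up to constant factors, to a frame. With their eigenvalues $\lambda_a$, they satisfy $y\le Ce_j$. Lemma~\ref{lem:lower} gives $\Theta_j\ge V-Ce_j$.

\emph{Upper bound.} Let $\ell=\ell_j-1$. We verify the hypotheses of Lemma~\ref{lem:upper} with $\lambda=d$ and $T=c\ell$. Say that $h$ \emph{has order $\nu$} if $\sup_{B_{j+s}}|h|\le C2^{-\nu s}$ for $0\le s\le\ell$. Fix a frame with cutoff $\alpha$ and a small $\sigma>0$. Below, $C_0$ denotes constants independent of $\sigma$.

Apply Lemma~\ref{lem:growth}(b), with a gap ending at $d_a-\sigma$, to any approximants of $f_a$. We obtain approximants of order $d_a-\sigma$. Indeed, the correction tends to zero, because its limit involves only lower degrees and vanishes to order $d_a-\sigma$. After subtracting constants, we have $F(p)=0$.

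Let $x\in B_{j+s}\setminus B_{j+s+1}$ with $0\le s\le\ell$. By the choice of $\alpha$, there is $f=\sum c_af_a$ with $\|f\|_{j+s}=1$ and $|f(x)|\ge c$. For each degree $\nu<\alpha$, Lemma~\ref{lem:growth}(a) applied to $\sum_{d_a\le\nu}c_af_a$ gives
\[
\max_{d_a\le\nu}|c_a|\le C2^{(\nu+\sigma)s}\Big(1+\sum_{d_a>\nu}|c_a|2^{-(d_a-\sigma)s}\Big).
\]
By downward induction, $|c_a|\le C2^{(d_a+C_0\sigma)s}$. Therefore
\begin{equation}\label{eq:Psi}
\Psi(x)\ge-(1+C_0\sigma)s\log4-C .
\end{equation}

Fix $I$ and let $\nu=m(d_I-n)$. We must show that $|g_I|\le Ce^{-\nu T/2}$ on $\{\Psi<-T\}$, and may assume that $\nu>0$. Choose $\tau>0$ so that $[\nu-4\tau,\nu+4\tau]$ contains no degree other than possibly $\nu$, and take $\sigma\ll\tau$. Choose monomials forming a basis of the functions of degree at most $\nu$ on $\CC$. Apply Lemma~\ref{lem:growth}(b) to their span. This gives
\[
g_I=P(F)+Q(F)+h,
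\]
where $P$ has degree $\nu$, $Q$ involves lower degrees, both have bounded coefficients, and $h$ has order $\nu+\tau$.

The functions $P(F)$ and $g_I$ have order $\nu-C_0\sigma$, the latter by the gradient estimate. So $Q(F)$ has order $\nu-\tau$. Lemma~\ref{lem:growth}(a) with exponent $\nu-3\tau$ now shows that the coefficients of $Q$ are $O(2^{-2\tau\ell})$. If $T=c\ell$ with $c$ small, then $P(F)$ and $Q(F)$ satisfy the required bound. So does $h$, by \eqref{eq:Psi}. Lemma~\ref{lem:upper} gives $\Theta_j\le v(d)+Ce_j=V+Ce_j$. Together with the lower bound, this is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:loj}]
Let $Y(T)=\sum_{\ell_j\ge T}\delta_j$, and suppose that $Y(4T)\ne0$. By averaging and the Cauchy--Schwarz inequality, each half of the neck contains an index with $2T\le\ell_j\le3T$ and $e_j\le C/T+C\sqrt{Y(T)/T}$. Lemma~\ref{lem:loj} bounds the increase of $a_j$ between these two indices. Hence
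\[
Y(4T)\le C/T+C\sqrt{Y(T)/T}.
\]
The numbers $z_k=4^kY(4^k)$ thus satisfy $z_0\le C$ and $z_{k+1}\le C+C\sqrt{z_k}$. So they are bounded.
\end{proof}

\section{The Schauder estimate}\label{sec:schauder}

\subsection{A monotonicity formula}

At a good scale $j$, define for a real function $u$
\[
\EE(t)=\inf_h\int_{D_t}(4^ju-h)^2(t-\phi_j),\qquad N_j(u)=\EE(1)^{1/2},
\]
where $h$ ranges over real pluriharmonic functions on $D_t$. Then $N_j$ is a seminorm, and $c[u]_j\le N_j(u)\le C[u]_{j-1}$.

\begin{lemma}\label{lem:monotone}
Let $u$ be harmonic on $B_{j-1}$, and let $N=N_j(u)$. There is a function $h$ on $B(0.9)$, differing from $4^ju$ by a pluriharmonic function, such that $\|h\|_{L^2(B(0.9))}\le CN$ and $S=\|\nabla^{2,0}h\|_{L^2(B(3/4))}$ satisfies
\[
S^4\le CN^3\Big(\big(1+C(\zeta_j+\zeta_{j+1})\big)N-N_{j+1}(u)\Big).
\]
The last factor is nonnegative.
\end{lemma}

\begin{proof}
Fix $t\in[\frac14,1]$, and put $w=t-\phi$ and $\epsilon=4^{-j}$. Let $\Pi$ be the projection in $L^2(D_t,w\,\omega^n)$ onto the orthogonal complement of the holomorphic functions. We claim that the Hermitian form
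\[
\QQ(z,z')=\int_{D_t}\langle\bar\partial z,\bar\partial z'\rangle w^2-(2-\epsilon)\int_{D_t}\Pi z\,\overline{\Pi z'}\,w
\]
is nonnegative.

We use the device of Berndtsson--Charpentier \cite{BC}. On $D_{t'}$ with $t'<t$, let $z$ be orthogonal to the holomorphic functions for the weight $w^2$. Then $z/w$ is orthogonal to them for the weight $w^3$. Since $0<w\le1$, the curvature of this weight plus the Ricci form is at least $(3-\epsilon)\omega/w+3\sqrt{-1}\partial\phi\wedge\bar\partial\phi/w^2$. Also $\bar\partial(z/w)=\bar\partial z/w+z\bar\partial\phi/w^2$. H\"ormander's estimate gives
\[
\int|z|^2w\le\frac1{3-\epsilon}\int|\bar\partial z|^2w^2+\frac13\int|z|^2w .
\]
Letting $t'\uparrow t$ proves the claim.

Let $h$ now denote the minimizing difference in $\EE(t)$. It is harmonic, and $\Pi h=h$. The function $\EE$ is nondecreasing. Using $h$ as a competitor for smaller $t$ gives $\EE'(t)\ge\int_{D_t}h^2$ almost everywhere. Since $Z\le0$,
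\[
\int|\bar\partial h|^2w^2=\tfrac12\int h^2\Delta w^2=\int h^2(|\partial\phi|^2-nw)\le t\int h^2-(n+1)\EE(t).
\]
Here the integration by parts is justified by exhausting $D_t$. Consequently,
\[
t\EE'\ge(n+3-\epsilon)\EE+\QQ(h,h).
\]
Put $\zeta=\zeta_j+\zeta_{j+1}$. By Lemma~\ref{lem:potential}, $N_{j+1}(u)^2\le4^{n+3}\EE(\frac14+C\zeta)$. Integrating, we find $t\in[\frac12,1]$ with
\begin{equation}\label{eq:drop}
N_{j+1}(u)^2\le(1+C\zeta)N^2-c\,\QQ(h,h).
\end{equation}
For this $t$ we have $\|h\|_{L^2(B(0.9))}\le CN$.

Put $e=\bar\xi h-h$, so that $e_{\bar k}=\phi_ih_{\bar i\bar k}$. For compactly supported $z$, integration by parts gives $\QQ(h,z)=\int(2e+\epsilon h)\bar zw$. Let $\chi(\phi)$ be a cutoff equal to one on $B(3/4)$ and supported in $B(0.85)$. Integrating by parts twice, we obtain
\[
\int\chi\,|h_{\bar i\bar k}|^2=-\int\chi'e_{\bar k}h_k+O(\epsilon N^2)=\int\chi''e\,\xi h+O(\epsilon N^2).
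\]
Take $z=\chi''\bar\xi h/w$. Interior estimates give $\QQ(z,z)\le CN^2$. The Cauchy--Schwarz inequality for $\QQ$ now yields $S^2\le CN\QQ(h,h)^{1/2}+C\epsilon N^2$. Combine this with \eqref{eq:drop}.
\end{proof}

\subsection{Summability and iteration}

Proposition~\ref{prop:loj} just fails to bound $\sum\delta_j^{1/2}$. The next proposition gains what is missing.

\begin{proposition}\label{prop:sum}
On the necks of Proposition~\ref{prop:loj}, we have $\sum_j\zeta_j\le C$, provided that $\epsilon$ is small.
\end{proposition}

\begin{proof}
Let $x_j=N_j(\psi_j)\le C\delta_j^{1/2}$. At scale $j$, write $4^j\psi_j=4^ju+v$ on $B(2)$, with $u$ harmonic and $v$ as in \eqref{eq:v}. Apply Lemma~\ref{lem:monotone} to $u$. Then $N\le C\delta_j^{1/2}$, and
\begin{equation}\label{eq:S}
S^4\le C\delta_j^{3/2}z_j,\qquad z_j:=x_j-x_{j+1}+C\delta_j^{1/2+\gamma}\ge0 .
\end{equation}

Let $\chi(\beta)$ be a cutoff equal to one on $B(1/2)$ and supported in $B(3/4)$. Put $\chi_1(s)=s\chi'(s)+(2n-1)\chi(s)$. Since $h$ is harmonic, the first two identities in \eqref{eq:E} give
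\[
\int\chi\langle\nabla^2\beta,\nabla^2h\rangle=\int(\tilde q-1)\chi_1'(\beta)\langle\nabla\beta,\nabla h\rangle+O(4^{-j}N)=O(\delta_jN).
\]
Split the left side into types. The $(2,0)$ and $(0,2)$ parts contribute $O(\delta_j^{1/2}S)$, by \eqref{eq:q}. For the $(1,1)$ part, we have $\ddb\beta=\omega+\ddb h+\ddb v$ at scale $j$. The form $\ddb h$ is primitive and coclosed. So $\omega$ contributes nothing, and $v$ contributes $O(\|v\|_{W^{1,2}}N)$ after an integration by parts. Hence
\[
\int_{B(1/2)}|\ddb h|^2\le C\delta_j^{1/2}S+C\delta_j^{1+\gamma}.
\]
Lemma~\ref{lem:poincare} with small $\eta$, together with \eqref{eq:S}, now gives
\begin{equation}\label{eq:recursion}
x_{j+3}\le\tfrac12x_j+C\delta_j^{7/16}z_j^{1/8}+C\delta_j^{(1+\gamma)/2}.
\end{equation}

Consider the indices with $T\le\ell_j<2T$, which form at most two intervals. On them, Proposition~\ref{prop:loj} and H\"older's inequality give $x_j\le CT^{-1/2}$ and $\sum\delta_j^{1/2+s}\le CT^{-2s}$ for $0\le s\le\frac12$. Telescoping gives $\sum z_j\le CT^{-2\gamma}$. Therefore
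\[
\sum\delta_j^{7/16}z_j^{1/8}\le\Big(\sum\delta_j^{1/2}\Big)^{7/8}\Big(\sum z_j\Big)^{1/8}\le CT^{-\gamma/4}.
\]
Sum over dyadic $T$ and use \eqref{eq:recursion}. We obtain $\sum x_j\le C$ on the whole neck. Finally, $\zeta_j\le Cx_{j-3}+C\delta_j^{1/2+\gamma}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:schauder}]
At good scales, $\Theta_j$ lies in a fixed compact interval. Cover it by finitely many of the intervals $|\Theta-V|<\epsilon$ given by Propositions~\ref{prop:loj} and~\ref{prop:sum}. The sequence $a_j$ is monotone, and $\sum\delta_j\le C$. So every finite interval of indices is a union of boundedly many such necks and boundedly many other indices.

Let $\Lambda=\|\Delta u\|_{C^\alpha}$ and $u'=u-\Delta u(p)\varphi/n$. Then $|\Delta u'|\le C2^{-j\alpha}\Lambda$ on $B_{j-1}$. On a neck, solve the Dirichlet problem on $B_{j-1}$ and apply Lemma~\ref{lem:monotone}. This gives
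\[
N_{j+1}(u')\le\big(1+C(\zeta_j+\zeta_{j+1})\big)N_j(u')+C2^{-j\alpha}\Lambda .
\]
At the other indices, use $[u']_{j+1}\le C[u']_j$. Proposition~\ref{prop:sum} and the bound $[\varphi]_j\le C$ yield
\begin{equation}\label{eq:all}
[u]_k\le C([u]_j+\Lambda)\qquad\text{for all }k\ge j.
\end{equation}
By Taylor expansion, $|\ddb u|(p)\le C\liminf_k[u]_k$. This proves \eqref{eq:schauder}.

Since $\sum\delta_j\le C$, Lemma~\ref{lem:poincare} applies at some $j\le j(\eta)$. Use \eqref{eq:all} from $0$ to $j$ and from $j+2$ to infinity. This proves \eqref{eq:schauder2} with $C\eta$ in place of $\eta$.
\end{proof}

\section{The sharp curvature bounds}\label{sec:flow}

Let $\omega_t$, $t<0$, be the self-similar solution of $\partial_t\omega_t=-\Ric(\omega_t)$ with $\omega_{-1}=\omega$. By \eqref{eq:LZ}, $\scal\le C_n/|t|$. By \eqref{eq:shrinker}, $\omega_t/|t|$ is the curvature form of a metric on $-K_X$. An \emph{induced flow} is a parabolic rescaling and time translation of such a solution.

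The entropy of a K\"ahler--Ricci shrinker is bounded below in terms of $n$ \cite[Theorem~0.1]{Zh}. By the noncollapsing theorem of Li--Wang \cite{LW}, a ball of radius $r$ on which $\scal\le r^{-2}$ therefore has volume at least $\kappa_nr^{2n}$. In this section, constants depend only on $n$ unless indicated otherwise.

\subsection{From scalar curvature to Ricci curvature}

\begin{lemma}\label{lem:small}
Consider a sequence of induced flows with $|\Ric|\le1$ and $\scal\to0$ uniformly on $B_{g_0}(x,1)\times[-1,0]$. Suppose that $B_{g_0}(x,1)$ is relatively compact in an open set on which $\omega_0$ satisfies \textup{(ii)}. Then $|\Ric|(x,0)\to0$.
\end{lemma}

\begin{proof}
The function $\theta=\int_{-1}^0\log(\omega_0^n/\omega_t^n)\,\d t$ tends to zero on the ball, and
\[
\Ric(\omega_0)+\ddb\theta=\omega_{-1}-\omega_0\ge-\omega_0
\]
everywhere. So the open set is admissible at time $0$.

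On the cylinder, the metrics are uniformly equivalent and $\square\scal=\frac12|\Ric|^2$ is bounded. The parabolic De Giorgi--Nash--Moser estimate \cite{SC} and interpolation give $\scal(\cdot,0)\to0$ in $C^\alpha$ on smaller balls, for some $\alpha>0$.

Let $\chi$ be a spatial cutoff. Testing the equation with $\chi^2\scal$, and then with $\chi^2$, shows that $\chi|\d\scal|$ and $\chi|\Ric|$ tend to zero in spacetime $L^2$. Consider
\[
I(t)=\int\chi^2\Ric(\omega_t)^2\wedge\omega_t^{n-2}=\frac1{n(n-1)}\int\chi^2\big(\scal^2-\tfrac12|\Ric|^2\big)\omega_t^n .
\]
Since $\partial_t\Ric(\omega_t)=\ddb\scal$, one integration by parts bounds $I'$ in $L^2([-1,0])$. As $I\to0$ in $L^1$, we get $I(0)\to0$. So $\chi|\Ric|\to0$ in $L^2$ at time $0$.

By Lemma~\ref{lem:stein}, $\Ric(\omega_0)=\ddb u$ on a ball of definite size, where $u=m^{-1}\log|\Omega|^2$ is uniformly bounded. Apply \eqref{eq:schauder2} on this ball, pass to the limit, and let $\eta\to0$.
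\end{proof}

\begin{proposition}\label{prop:ricci}
Suppose that an induced flow has $\scal\le r^{-2}$ on the balls $B_{g_t}(x,r)$ for $t_0-r^2\le t\le t_0$. Suppose also that these balls lie in an open set on which each of the metrics $r^{-2}\omega_t$ satisfies \textup{(ii)}. Then $|\Ric|(x,t_0)\le Cr^{-2}$.
\end{proposition}

\begin{proof}
Otherwise there are examples with $r=1$ and $|\Ric|(x,t_0)\to\infty$. Apply Perelman's point selection \cite[Section~10.1]{Pe} to $|\Ric|$. The distance distortion estimate used there \cite[Lemma~8.3]{Pe} requires only a Ricci bound. We obtain points $(y,s)$ with $Q=4|\Ric|(y,s)\to\infty$, such that $B_{g_s}(y,2Q^{-1/2})\times[s-Q^{-1},s]$ lies in the given region and $|\Ric|\le Q$ on it. Rescaling by $Q$ contradicts Lemma~\ref{lem:small}.
\end{proof}

Take the open set to be $X$ and $r^2=c|t_0|$. We obtain
\begin{equation}\label{eq:typeI}
|\Ric|\le C/|t|\qquad\text{on }X\times(-\infty,0).
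\end{equation}
This remains true if an earlier time is relabelled as time $0$. By \cite[Lemma~8.3]{Pe}, it implies
\begin{equation}\label{eq:distance}
d_s\le d_t+C|s|^{1/2}\quad(s\le t),\qquad
\square\tilde d\ge(\Lambda/2-C)|t|^{-1/2}\quad\text{on }\{\tilde d\ge0\}.
\end{equation}
Here $\tilde d=d_t(x,\cdot)-\Lambda|t|^{1/2}$ with $\Lambda\ge1$, and the second inequality holds in the barrier sense. Fix a smooth nonincreasing function $\chi$, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$, with $\chi''\ge-C\chi$.

\subsection{Scalar curvature and exactness}

We first show that small scalar curvature at one point forces exactness on a large ball.

\begin{proposition}\label{prop:exact}
There is $\epsilon_n>0$ with the following property. If $r^2\scal(x,t_0)\le\epsilon_n$, then the balls $B_{g_t}(x,r)$, $t_0-r^2\le t\le t_0$, lie in a Stein open set on which every $\omega_t$ has a K\"ahler potential.
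\end{proposition}

\begin{proof}
Normalize a sequence of counterexamples so that $r=1$, $t_0=0$, and $\scal(x,0)\to0$. For large $\Lambda$, \eqref{eq:distance} shows that $e^{-Ct}\chi(\tilde d)$ is a subsolution of the heat equation. Since $\scal$ is a nonnegative supersolution,
\[
\inf_{B_{g_{-1/2}}(x,\Lambda+2)}\scal(\cdot,-\tfrac12)\le C\scal(x,0)\longrightarrow0 .
\]
By \eqref{eq:typeI}, the weak Harnack inequality and the H\"older estimate \cite{SC} apply for $t\le-\frac12$. They give $\scal\to0$ uniformly on $B_{g_{-1}}(x,A)\times[-A,-1]$ for every $A$. By Lemma~\ref{lem:small}, the same holds for $|\Ric|$.

Apply Lemma~\ref{lem:stein} at time $-A$ and scale $c\sqrt A$. We obtain a Stein set $W\supset B_{g_{-A}}(x,c'\sqrt A)$, on which $\omega_{-A}$ has a potential. On $W$ we have $\Ric(\omega_t)=m^{-1}\ddb\log|\Omega|_{g_t}^2$ for all $t$. So every $\omega_t$ has a potential there. For late terms of the sequence, $W$ contains $B_{g_{-1}}(x,c'\sqrt A/2)$. If $A$ is large, then by \eqref{eq:distance} this ball contains $B_{g_t}(x,1)$ for $-1\le t\le0$. This is a contradiction.
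\end{proof}

On a Stein set with a K\"ahler potential, (ii) holds at every scale. Hence \emph{Proposition~\ref{prop:ricci} holds without its second hypothesis}: apply it with radius $\epsilon_n^{1/2}r$.

Conversely, exactness forces a curvature bound up to the singular time. Let $\varrho_s$ be the exactness radius of $\omega_s$.

\begin{proposition}\label{prop:decay}
There is $A=A_n$ with the following property. If $\varrho_s(x)>A|s|^{1/2}$ for some $s<0$, then $|\Ric|(x,t)\le C/|s|$ for all $t<0$.
\end{proposition}

\begin{proof}
Rescale so that $s=-1$. Balls without a subscript refer to $g=g_{-1}$. By \eqref{eq:shrinker}, $\Ric(\omega)=\d\sigma'$ on $B(x,A)$ for some one-form $\sigma'$.

\emph{Step 1: a bounded primitive.} By Lemma~\ref{lem:stein} and the gradient estimate, $\Ric(\omega)$ has a uniformly bounded primitive on every ball of some fixed radius $r_1<1$. By noncollapsing and volume comparison in the universal cover of such a ball, every sufficiently short loop at its center has finite order; compare \cite{An}. So there is a fixed $r>0$ such that closed one-forms on $B(y,r_1)$ are exact on $B(y,10r)$.

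Choose a maximal $r$-separated set $\{y_a\}$ in $B(x,A-1)$. Let $\chi_a$ be a partition of unity with bounded gradients, subordinate to the balls $B(y_a,2r)$. Let $\sigma_a$ be the bounded local primitives, and write $\sigma'-\sigma_a=\d u_a$ on $B(y_a,10r)$. If two balls of the cover meet, then $u_a-u_b$ has bounded gradient on $B(y_a,6r)$. So it is within a bounded distance of a constant $c_{ab}=-c_{ba}$ there.

The coboundary of $(c_{ab})$ is bounded, and the nerve of the cover has at most $C_A$ vertices. After changing the $c_{ab}$ by at most $C_A$, we may therefore assume that they form a cocycle. The forms
\[
\sigma_a+\d\sum_b\chi_b(u_a-u_b-c_{ab})
\]
then agree on overlaps. They define a primitive $\sigma_0$ of $\Ric(\omega)$ on $B(x,A-1)$ with $|\sigma_0|\le C_A$.

\emph{Step 2: the Hodge heat flow.} Let $w=\log(\omega^n/\omega_t^n)$ and $\d^c=\sqrt{-1}(\bar\partial-\partial)$. Let $\d^*$ be the codifferential of $g_t$. On a smooth domain between $B(x,A-2)$ and $B(x,A-1)$, solve $\square v=-\frac12\d^*\sigma_0$ for $t\ge-1$, with zero initial and boundary values. Set
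\[
\sigma=\sigma_0+\tfrac12\d^cw+\d v .
\]
Then $\d\sigma=\Ric(\omega_t)$. We have $\partial_tw=\scal$, $\d^*\d^cw=0$, and $\d^*\Ric(\omega_t)=-\d^c\scal$. It follows that $\partial_t\sigma=-\frac12(\d\d^*+\d^*\d)\sigma$. The Weitzenb\"ock formula gives $\square|\sigma|^2=-|\nabla\sigma|^2\le-c|\Ric|^2$. Hence, for a suitable constant $C$,
\[
H=\scal+C|\sigma|^2\quad\text{satisfies}\quad\square H\le0 .
\]

By \eqref{eq:typeI}, $|t|^Cg\le g_t\le|t|^{-C}g$. Thus $|w|$ and $|\Delta w|$ grow at most like a fixed power of $|t|^{-1}$, and so does $|\d w|$ by the gradient estimate. The energy inequality gives $\int_{-1}^t\int|\d v|^2\le\int_{-1}^t\int|\sigma_0|^2$. Apply the mean value inequality to $H$ on cylinders whose size is a fixed power of $|t|$. We obtain
\begin{equation}\label{eq:rough}
H\le C_A|t|^{-N}\quad\text{on }B(x,A-3)\times[-\tfrac12,0),
\end{equation}
where $N\ge1$ depends only on $n$ and not on $A$.

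\emph{Step 3: localization.} We choose $\Lambda$ below in terms of $n$ and $N$. We then choose $A$ by \eqref{eq:distance} so that $\{\tilde d\le2\}\subset B(x,A-3)$ for $t\ge-\frac12$. Let $\tilde H=\chi(\tilde d)^{2N}H$. At a positive spatial maximum,
\[
\partial_t\tilde H\le\tilde H\Big(2N\frac{\chi'}\chi\square\tilde d-N\frac{\chi''}\chi+C_N\frac{\chi'^2}{\chi^2}\Big).
\]
If $\tilde H\ge C_A$ there, then \eqref{eq:rough} gives $\chi\ge|t|^{1/2}$. For large $\Lambda$, the first term then absorbs the third, by \eqref{eq:distance}. So $\partial_t\tilde H\le C\tilde H$ at such a point. We conclude that $\scal\le H\le C$ on $B_{g_t}(x,1)$ for $-\frac12\le t<0$.

Proposition~\ref{prop:ricci}, without its second hypothesis, now bounds $|\Ric|(x,t)$ for $t\ge-\frac14$. For earlier times, use \eqref{eq:typeI}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Proposition~\ref{prop:exact} at $t_0=-1$ gives $\scal\ge\epsilon_n\varrho^{-2}$. With \eqref{eq:LZ}, this also gives $\varrho\ge c$. The middle inequality in \eqref{eq:main} is Cauchy--Schwarz. For the upper bound, define
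\[
\ell(x)^2=1+\sup\{|s|:\ \varrho_s(x)>A|s|^{1/2}\},
\]
where the supremum of the empty set is zero. Proposition~\ref{prop:decay} and \eqref{eq:typeI} give
\begin{equation}\label{eq:ell}
|\Ric|(x,t)\le C\ell(x)^{-2}\qquad\text{for }t\le-1 .
\end{equation}
It remains to prove that $\varrho(x)\le C\ell(x)$ when $\ell(x)<\infty$.

Fix a large constant $K$ and start at $y=x$. Whenever $B(y,K\ell(y))$ contains a point with $\ell<\ell(y)/2$, move to that point. Since $\ell\ge1$, this process stops. We obtain a point $y$ with $d(x,y)\le2K\ell(x)$ and $\ell(y)\le\ell(x)$, such that $\ell\ge\ell(y)/2$ on $B=B(y,K\ell(y))$.

Let $s=-\ell(y)^2$. By \eqref{eq:ell}, $g_s\ge c^2g$ on $B$, with $c$ independent of $K$. Thus $B$ contains $B_{g_s}(y,cK\ell(y))$. By the definition of $\ell$, we have $\varrho_s(y)\le A\ell(y)$. Choose $K>A/c$. Then $\omega_s$ is not exact on $B$. Since $[\omega_s]=|s|[\omega]$, neither is $\omega$. Hence $\varrho(x)\le3K\ell(x)$.\qed

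\begin{proof}[Proof of Corollary~\ref{cor:main}]
Parts (a) and (b) follow from Theorem~\ref{thm:main} and the inequality $\varrho(y)\le\varrho(x)+d(x,y)$.

For (c), suppose that $\varrho(x)>A$. The same then holds near $x$. By Proposition~\ref{prop:decay}, $g_t\ge cg$ near $x$ for $-1\le t<0$. The $g_t$-area of a compact holomorphic curve is proportional to $|t|$, so no such curve passes through $x$. Thus $\varrho\le A+d(\cdot,\Sigma)$, and Theorem~\ref{thm:main} gives the lower bound. If the Fano fibration is not birational, then all its fibers are projective of positive dimension, and $\Sigma=X$.
\end{proof}

{\small
\begin{thebibliography}{LOQW}
\bibitem[An]{An} M.~Anderson, On the topology of complete manifolds of non-negative Ricci curvature, \emph{Topology} 29 (1990).
\bibitem[BT]{BT} E.~Bedford and B.~A.~Taylor, A new capacity for plurisubharmonic functions, \emph{Acta Math.} 149 (1982).
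\bibitem[Be]{Be} B.~Berndtsson, Subharmonicity properties of the Bergman kernel and some other functions associated to pseudoconvex domains, \emph{Ann. Inst. Fourier} 56 (2006).
\bibitem[BC]{BC} B.~Berndtsson and P.~Charpentier, A Sobolev mapping property of the Bergman kernel, \emph{Math. Z.} 235 (2000).
\bibitem[BL]{BL} B.~Berndtsson and L.~Lempert, A proof of the Ohsawa--Takegoshi theorem with sharp estimates, \emph{J. Math. Soc. Japan} 68 (2016).
\bibitem[Bl]{Bl} Z.~B\l ocki, A lower bound for the Bergman kernel and the Bourgain--Milman inequality, \emph{Lecture Notes in Math.} 2116 (2014).
\bibitem[Ce]{Ce} U.~Cegrell, The general definition of the complex Monge--Amp\`ere operator, \emph{Ann. Inst. Fourier} 54 (2004).
\bibitem[CC]{CC} J.~Cheeger and T.~Colding, Lower bounds on Ricci curvature and the almost rigidity of warped products, \emph{Ann. of Math.} 144 (1996).
\bibitem[CCT]{CCT} J.~Cheeger, T.~Colding and G.~Tian, On the singularities of spaces with bounded Ricci curvature, \emph{Geom. Funct. Anal.} 12 (2002).
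\bibitem[Ch]{Chen} B.-L.~Chen, Strong uniqueness of the Ricci flow, \emph{J. Differential Geom.} 82 (2009).
\bibitem[CLY]{CLY} B.~Chow, P.~Lu and B.~Yang, Lower bounds for the scalar curvatures of noncompact gradient Ricci solitons, \emph{C. R. Math.} 349 (2011).
\bibitem[Co]{Co} T.~Colding, New monotonicity formulas for Ricci curvature and applications I, \emph{Acta Math.} 209 (2012).
\bibitem[CM]{CM} T.~Colding and W.~Minicozzi, On uniqueness of tangent cones for Einstein manifolds, \emph{Invent. Math.} 196 (2014).
\bibitem[CH]{CH} R.~Conlon and H.-J.~Hein, Asymptotically conical Calabi--Yau manifolds I, \emph{Duke Math. J.} 162 (2013).
\bibitem[De]{De} J.-P.~Demailly, \emph{Complex analytic and differential geometry}, online book.
\bibitem[Do]{Do} S.~Donaldson, K\"ahler metrics with cone singularities along a divisor, in \emph{Essays in mathematics and its applications}, Springer, 2012.
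\bibitem[DS1]{DS1} S.~Donaldson and S.~Sun, Gromov--Hausdorff limits of K\"ahler manifolds and algebraic geometry, \emph{Acta Math.} 213 (2014).
\bibitem[DS2]{DS2} S.~Donaldson and S.~Sun, Gromov--Hausdorff limits of K\"ahler manifolds and algebraic geometry II, \emph{J. Differential Geom.} 107 (2017).
\bibitem[GZ]{GZ} Q.~Guan and X.~Zhou, A solution of an $L^2$ extension problem with an optimal estimate and applications, \emph{Ann. of Math.} 181 (2015).
\bibitem[HS]{HS} H.-J.~Hein and S.~Sun, Calabi--Yau manifolds with isolated conical singularities, \emph{Publ. Math. IH\'ES} 126 (2017).
\bibitem[JS]{JS} W.~Jian and J.~Song, Type I estimates for the K\"ahler--Ricci flow I, arXiv:2609.39620.
\bibitem[LOQW]{LOQW} F.~Li, J.~Ou, Y.~Qu and G.~Wu, Curvature estimates for gradient shrinking Ricci solitons, arXiv:2611.11799.
\bibitem[LW]{LW} Y.~Li and B.~Wang, Heat kernel on Ricci shrinkers, \emph{Calc. Var. Partial Differential Equations} 59 (2020).
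\bibitem[LZ]{LZ} Y.~Li and J.~Zhang, Scalar curvature bounds and tangent cones for K\"ahler--Ricci shrinkers, arXiv:2610.05643.
\bibitem[LS]{LS} G.~Liu and G.~Sz\'ekelyhidi, Gromov--Hausdorff limits of K\"ahler manifolds with Ricci curvature bounded below II, \emph{Comm. Pure Appl. Math.} 74 (2021), arXiv:1903.04390.
\bibitem[MSY]{MSY} D.~Martelli, J.~Sparks and S.-T.~Yau, Sasaki--Einstein manifolds and volume minimisation, \emph{Comm. Math. Phys.} 280 (2008).
\bibitem[MW]{MW} O.~Munteanu and J.~Wang, Geometry of shrinking Ricci solitons, \emph{Compos. Math.} 151 (2015).
\bibitem[Pe]{Pe} G.~Perelman, The entropy formula for the Ricci flow and its geometric applications, arXiv:math/0211159.
\bibitem[SC]{SC} L.~Saloff-Coste, Uniformly elliptic operators on Riemannian manifolds, \emph{J. Differential Geom.} 36 (1992).
\bibitem[SZ]{SZ} S.~Sun and J.~Zhang, K\"ahler--Ricci shrinkers and Fano fibrations, arXiv:2410.09661.
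\bibitem[Zh]{Zh} J.~Zhang, Some uniform estimates for K\"ahler--Ricci shrinkers, arXiv:2608.30779.
\end{thebibliography}
}

\end{document}
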